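# Finiteness of the cohomology of stacks of shtukas over the Bernstein center at an arbitrary place

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a split group, Xue showed that the compactly supported cohomology of a stack of shtukas is finitely generated over the spherical Hecke algebra at an unramified place. We prove finite generation over the center of the Hecke algebra at any place and any level. The result holds for every connected reductive group, with integral coefficients in any Hecke-equivariant constructible complex, and it extends to Igusa varieties. For generic legs, $r$ explicit central operators suffice, where $r$ is the semisimple rank over the function field. This number cannot be lowered in general.

## Introduction

Throughout, $X$ is a geometrically connected smooth projective curve over $\mathbb F_q$, of characteristic $p$, with function field $F$ and adèle ring $\mathbb A$. We take any connected reductive group $G$ over $F$, and a smooth affine model $\mathcal G$ over $X$ with connected fibres. A level structure on a finite subscheme $N\subset X$ is a particular choice of $\mathcal G$. We fix a subgroup $\Xi\subset Z_G(\mathbb A)$ which the degree map identifies with a lattice in $\operatorname{Hom}(X^*(G)_F,\mathbb R)$. Coefficients lie in the ring of integers $\mathcal O_E$ of a finite extension $E$ of $\mathbb Q_\ell(\sqrt q)$, with $\ell\ne p$.

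Let $k\supset\mathbb F_q$ be algebraically closed, let $\bar x\in X^I(k)$ be a finite family of legs, and let $u$ be a place lying under no leg. For a compact open subgroup $K\subset G(F_u)$, write $Y_K$ for the stack of bounded $\mathcal G$-shtukas with legs $\bar x$ and level $K$ at $u$, taken modulo $\Xi$. Let $\mathcal F$ be a bounded constructible $\mathcal O_E$-complex which is equivariant for the Hecke correspondences at $u$ (see 2.1.2), for instance a Satake sheaf. The integral Hecke algebra $\mathscr H_K$ acts on $H^j_c(Y_K,\mathcal F)$.

Xue [X2, Theorem 2] proved that $H^j_c(Y_K,\mathcal F)\otimes E$ is finitely generated over $\mathscr H_K\otimes E$ when

1. $G$ is split, with level $N$;
2. $u\notin N$ and $K=G(\mathcal O_u)$;
3. $\mathcal F$ is a Satake sheaf and the legs lie over the generic point of $X$.

She later obtained integral coefficients [X3, §5], and her smoothness theorem [X4] carries the result to all points of $(X\smallsetminus N)^I$. For $\mathrm{PGL}_2$, a finiteness statement of this kind appears earlier in [YZ]. The case $u\in N$ is left open in [X2, Remark 2.5.3], and the introduction of [X4] records that the non-split case had not been written. We know of no later treatment of either case.

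We remove all three restrictions.

**Theorem 1.** *There are finitely many explicit elements $T_i$ of the center of $\mathscr H_K$ such that every $H^j_c(Y_K,\mathcal F)$ is a finitely generated module over $\mathscr A=\mathcal O_E[(T_i)]$. If $G$ is quasi-split at every place lying under a leg (for instance if the legs are generic), the number of the $T_i$ is the semisimple $F$-rank of $G$.*

When $u$ carries a leg, one fixes the $G$-isocrystal $b$ at $u$. The tower $(Y_K)$ becomes a tower of Igusa varieties, and $G(F_u)$ is replaced by the $\sigma$-centralizer $J_b(F_u)$.

**Theorem 2.** *For every $b$, the first assertion of Theorem 1 holds for the Igusa tower of $b$ and every compact open subgroup $K\subset J_b(F_u)$.*

We keep the strategy of [X2]: on deep Harder–Narasimhan strata, a suitable Hecke operator should act as a translation. Section 1 shows on an example what goes wrong at a ramified place. The proof, in Section 2, makes three changes.

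1′. Instability is measured on a cover of $X$ that splits $G$, by estimates in the style of Harder's reduction theory [Ha].

2′. The $T_i$ are excursion operators in the integral Bernstein center [FS] (see also [GL]). The idea of using these for integral finiteness statements comes from [DHKM]. To make them respect the truncations, we modify the truncations by conditions on constant terms. Filtrations defined by constant terms, and their Rees modules, appear in a local setting in [BK].

3′. Constant terms are taken on the fibres of the map from $Y_K$ to its quotient by all Hecke correspondences at $u$, a quotient familiar from the theory of Igusa stacks. The contractibility of deep strata, proved geometrically in [X1], is replaced by an admissibility argument valid for any $\mathcal F$.

Section 3 shows that the number of operators is optimal. It also shows that V. Lafforgue's Hecke-finite cohomology is finite dimensional for every $G$, and that Hecke-finiteness can be tested at a single arbitrary place.

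## 1. An example: $\mathrm{SL}_2$ without legs

This section is only an illustration and is not used later. Let $B$ be the upper triangular subgroup of $G=\mathrm{SL}_2$, and let $U$ be the group of $F_u$-points of its unipotent radical. Far out in a cusp, automorphic functions are modelled on $\mathcal O_E[U\backslash G(F_u)/K]$. This module is graded by height. Left translation by $z=\operatorname{diag}(t^{-m},t^m)$, where $t$ is a uniformizer and $m>0$, raises the height.

If $K=G(\mathcal O_u)$, the top-degree term of the operator $KzK$ is translation by $z$, up to a unit. One can therefore climb the cusp by induction. If $K$ is a principal congruence subgroup and $m$ is large, the top-degree term kills the class of every $g\in G(\mathcal O_u)$ outside $B(\mathcal O_u)K$, and it is not surjective.

A suitable element of the Bernstein center does act on this module as a unit times $z$, plus lower terms. On points, however, it may produce terms above the expected height, which cancel only after summation over $U$-orbits. In the presence of legs we must show that such terms contribute nothing to cohomology. This is the role of Lemmas 2.4.5 and 2.5.3.

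## 2. Proof of Theorems 1 and 2

### 2.1. Towers of shtukas and their cohomology

**2.1.1.** Let $t$ be a uniformizer at $u$, let $\bar u\in X(k)$ lie over $u$, and let $\sigma$ denote the $q$-Frobenius of the base. Put $\sigma_u=\sigma^{\deg u}$. We choose $b\in G(\breve F_u)$ decent in its $\sigma_u$-conjugacy class. This means that $(b\sigma_u)^s=(s\beta)(t)\sigma_u^s$ for some $s>0$, where $\beta$ is the Newton cocharacter. The $\sigma$-centralizer $\mathbf J$ of $b$ is an $F_u$-form of the centralizer of $\beta$. Put $J=\mathbf J(F_u)$. Theorem 1 is the case $b=1$.

For a perfect $k$-algebra $R$, consider triples $(\mathcal E,\phi,\psi)$, where:

- $\mathcal E$ is a $\mathcal G$-torsor on $X_R$;
- $\phi:\sigma^*\mathcal E\to\mathcal E$ is an isomorphism away from $u$ and the legs, and in a fixed faithful representation the poles of $\phi^{\pm1}$ at the legs have order at most a fixed integer;
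- $\psi$ is a trivialization of $\mathcal E$ over $\mathcal O_u\hat\otimes R$ which turns $\phi$ into $b\sigma$. Here $b$ is placed at $\bar u$, and $1$ at the other points over $u$.

The group $J$ acts on the right by regluing at $u$. The group $\Xi$ permutes freely the open and closed pieces indexed by the degree. Let $\widetilde Y$ be the quotient by $\Xi$, and put $Y_K=[\widetilde Y/K]$.

Stacks of bounded shtukas are Deligne–Mumford and of finite type over $\operatorname{Bun}_{\mathcal G}$ [AH, §3]. The locus where the local shtuka at $u$ is geometrically isomorphic to $b\sigma$ is locally closed. Over its perfection, the trivializations $\psi$ form a profinite étale torsor under $K_b=J\cap\mathcal G(\breve{\mathcal O}_u)$ [HK, §2]. Hence $Y_K$ is the perfection of a Deligne–Mumford stack locally of finite type. Perfection does not affect étale cohomology, and "finite type" will always be meant up to perfection.

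**2.1.2.** The Hecke correspondences $\bigsqcup_{KgK}Y_{K\cap gKg^{-1}}\rightrightarrows Y_K$ form an étale groupoid. Its quotient $\mathcal Y=[\widetilde Y/J]$ does not depend on $K$, and $\operatorname{pr}:Y_K\to\mathcal Y$ is étale with fibre $J/K$.

A *Hecke-equivariant complex* is an object $\mathcal F$ of $D^b_c(\mathcal Y,\mathcal O_E)$. The Satake sheaves of [La, §§4, 12] and [X3] are examples, since regluing at $u$ changes nothing near the legs.

For $\ell$-power torsion coefficients, $R\Gamma_c$ extends from schemes to $\mathcal Y$ by étale codescent [LZ]. It commutes with colimits, and $R\Gamma_c(\mathcal Y,\operatorname{pr}_!-)=R\Gamma_c(Y_K,-)$. For an étale sheaf $\mathcal M$ of discrete $\mathcal O_E$-modules on $\mathcal Y$, put
$$\mathcal F_n=\mathcal F\otimes^L\mathcal O_E/\ell^n,\qquad \Phi_n(\mathcal M)=R\Gamma_c(\mathcal Y,\mathcal F_n\otimes^L_{\mathcal O_E}\mathcal M),\qquad \Phi=R\varprojlim\Phi_n .$$
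The functor $\Phi$ turns short exact sequences into triangles, and $\Phi_1(\mathcal M)=0$ implies $\Phi(\mathcal M)=0$. If $\Omega\subset Y_K$ is locally closed and of finite type, the projection formula gives
$$\Phi(\operatorname{pr}_!\mathcal O_{E,\Omega})=R\Gamma_c(\Omega,\mathcal F).$$
By definition, $H^j_c(Y_K,\mathcal F)$ is the colimit of the $H^j_c(\Omega,\mathcal F)$ over the open $\Omega$ of finite type.

Let $\mathcal L=\operatorname{pr}_!\mathcal O_E$. At a geometric point $y$ of $\widetilde Y$ its stalk is $\mathcal L_y=\mathcal O_E[J/K]$, where $gK$ stands for the point $ygK$. The algebra $\mathscr H_K=\operatorname{End}_J(\mathcal O_E[J/K])$ acts on $\mathcal L$. A double coset acts by pullback followed by trace, so this induces the usual Hecke action on cohomology.

**2.1.3.** The $T_i$ will come from the center of the category of smooth $\mathcal O_E[J]$-modules. This allows us to shrink $K$.

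Indeed, let $K'\subset K$ be open and normal. A resolution of $\mathcal O_E$ by finite free $\mathcal O_E[K/K']$-modules induces a resolution of $\mathcal O_E[J/K]$ by finite sums of copies of $\mathcal O_E[J/K']$. The $T_i$ commute with its differentials, so the spectral sequence
$$H_m(K/K',H^n_c(Y_{K'},\mathcal F))\Rightarrow H_c^{n-m}(Y_K,\mathcal F)$$
is $\mathscr A$-linear. It is therefore enough to prove that the total cohomology $H^*_c(Y_{K'},\mathcal F)$ is finitely generated.

*From now on $K$ is a pro-$p$ subgroup of $K_b$.* The automorphism group of a point of $Y_K$ embeds in $K$, so it is a finite $p$-group. Hence $H^*_c(\Omega,\mathcal F)$ is finitely generated over $\mathcal O_E$ whenever $\Omega$ is of finite type.

### 2.2. Harder–Narasimhan truncations

**2.2.1.** Let $F'/F$ be a finite Galois extension splitting $G$, with group $\Gamma$ and curve $X_{F'}$. Let $X'$ be a connected component of $X_{F'}\times_{\mathbb F_q}k$, and let $G_0$ be the split form of $G$.

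For $F'$ large enough, there are a $G_0$-bundle $\mathcal E_0$ on $X'$ and a homomorphism $\mathcal G_{X'}\to\operatorname{Aut}(\mathcal E_0)$ which is generically an isomorphism. To see this, make a first choice of $F'$. Then $\mathcal G_{X'}$ and $G_0$ agree outside finitely many points. At each of these, the group of integral points of $\mathcal G_{X'}$ is bounded, so it fixes the barycenter of a facet in the reduced building. After an extension with sufficiently divisible ramification index, this barycenter is conjugate to the standard vertex. The bounded group then lies in a conjugate of $G_0(\mathcal O)$. These conjugates define $\mathcal E_0$. Since $\mathcal G$ is smooth, the homomorphism extends by [BT, 1.7.6], applied to a Weil restriction.

Every $\mathcal E$ thus gives a $G_0$-bundle $\mathcal E'=\mathcal E_{X'}\times^{\mathcal G}\mathcal E_0$.

**2.2.2.** Let $y\in\widetilde Y(k')$ be a geometric point. A *parabolic of $y$* is a parabolic subgroup of the generic fibre of $\operatorname{Aut}(\mathcal E')$, or equivalently a parabolic reduction of $\mathcal E'$. The points $y$ and $yg$, for $g\in J$, have the same parabolics. The *type* of a parabolic is the set of simple roots not in its Levi.

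We recall the following from [Be] and [Sch]. There is a unique parabolic of $y$, called canonical, whose Levi bundle is semistable with slope $\tilde\nu(y)$ strictly positive on the roots of the unipotent radical. We regard $\tilde\nu(y)$ as a dominant rational coweight of $G_0^{\rm ad}$. It is upper semicontinuous, and $m_0\tilde\nu(y)$ is integral for a fixed integer $m_0>0$. Bundles of given degree and bounded $\tilde\nu$ form a stack of finite type.

For a set $A$ of simple roots, let $\chi_A$ be $m_0$ times the sum of the roots in the standard unipotent radical of type $A$. Write $\mathfrak n_P$ for the Lie algebra of the unipotent radical of $P$, and put
$$\deg_yP=m_0\deg(\mathfrak n_P\cap\operatorname{ad}\mathcal E').$$

Let $\Gamma'$ be the stabilizer of $X'$ in $\Gamma\times\sigma^{\mathbb Z}$. It is finitely generated and surjects onto both factors. Through the Galois action and $\phi$, it permutes the parabolics of $y$, and it acts on types through $\Gamma$. For fixed $w\in\Gamma'$, and for $h$ in a fixed compact subset of $J$,
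$$|\deg_y(wP)-\deg_yP|\ \text{ and }\ |\deg_{yh}P-\deg_yP|\ \text{ are bounded independently of } y \text{ and } P.\tag{1}$$
Indeed, both operations replace $\operatorname{ad}\mathcal E'$ by a lattice between $\operatorname{ad}\mathcal E'(-D)$ and $\operatorname{ad}\mathcal E'(D)$, for a fixed divisor $D$.

**Lemma 2.2.3.** *There is a constant $c_1$ such that the following hold for all $y$ and all $A\neq\emptyset$.*

*(i) The maximal degree of a parabolic of type $A$ differs from $\langle\chi_A,\tilde\nu(y)\rangle$ by at most $c_1$.*

*(ii) Suppose that $a=\min_{\alpha\in A}\langle\alpha,\tilde\nu(y)\rangle$ is positive. Then the parabolic $P_A(y)$ of type $A$ containing the canonical one has degree $\langle\chi_A,\tilde\nu(y)\rangle$. Every other parabolic of type $A$ has degree at most $\langle\chi_A,\tilde\nu(y)\rangle-a+c_1$.*

**Proof.** Let $V$ be the Weyl module of highest weight $\chi_A$. The flag variety of type $A$ embeds in $\mathbb P(V)$. So a parabolic $P$ of type $A$ is determined by a line subbundle of $V_{\mathcal E'}$, whose degree is $\deg_yP$.

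Let $M$ be the Levi of the canonical parabolic. Filter $V$ by submodules for this parabolic, so that each graded piece is an $M$-module on which the maximal central torus of $M$ acts by a character. The associated bundles have slopes $\langle\chi,\tilde\nu(y)\rangle$, with $\chi$ a weight of $V$. Semistable $M$-bundles form a bounded family up to central twists. Hence the degree of a line subsheaf of a graded piece exceeds the slope by a bounded amount. This gives the upper bound in (i).

The same boundedness provides a Borel reduction of the $M$-bundle whose degree is at bounded distance from $\tilde\nu(y)$. This gives the lower bound.

In (ii), start the filtration with the highest weight line, which corresponds to $P_A(y)$. Any other line subbundle maps nontrivially to the quotient. Every weight of that quotient is $\le\chi_A-\alpha$ for some $\alpha\in A$. ∎

**2.2.4.** Let $\nu(y)$ be the $\Gamma$-average of $\tilde\nu(y)$. By (1) and Lemma 2.2.3(i) for singletons $A$, the difference $\tilde\nu(y)-\nu(y)$ is bounded.

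Let $\Delta$ be the set of $\Gamma$-orbits of simple roots. For $S\subset\Delta$, "type $S$" means type $\bigcup_{i\in S}i$. We identify the $\Gamma$-invariant rational coweights of $G_0^{\rm ad}$ with $\mathbb Q^\Delta$ through the coordinates $\mu_i=\langle\chi_i,\mu\rangle$, and we order them coordinatewise. The coordinates $\nu_i(y)=\langle\chi_i,\tilde\nu(y)\rangle$ are integers and are upper semicontinuous in $y$. For an integer $c$, we write $\mu+c$ for the result of adding $c$ to every coordinate.

The $i$-th basis vector $\epsilon_i$ is a positive multiple of the sum of the simple coroots in the orbit $i$. Put $a_i(\mu)=\langle\alpha,\mu\rangle$ for any $\alpha\in i$. Since $a_i(\epsilon_j)\le0$ for $j\neq i$,
$$\nu\le\mu\ \text{ and }\ \nu_i\ge\mu_i-c\quad\Longrightarrow\quad a_i(\nu)\ge a_i(\mu)-c\,a_i(\epsilon_i).\tag{2}$$

For $\mu,\nu\in\mathbb Z^\Delta$, the function $y\mapsto\nu(y)$ defines an open substack $Y^{\le\mu}$ and a locally closed substack $Y^{=\nu}$ of $Y_K$. Put
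$$\mathcal L_\mu=\operatorname{pr}_!\mathcal O_{E,Y^{\le\mu}}\subset\mathcal L,\qquad \mathcal L_{=\nu}=\operatorname{pr}_!\mathcal O_{E,Y^{=\nu}}.$$
Every $f\in\mathcal L_y$ is a finite sum $\sum_\nu f^\nu$, with $f^\nu$ supported on the cosets $gK$ such that $\nu(yg)=\nu$.

**Lemma 2.2.5.** *The stack $Y^{\le\mu}$ is of finite type.*

**Proof.** On $Y^{\le\mu}$ the coweight $\tilde\nu$ is bounded. As in (1), each element of $\Gamma'$ moves $\deg\mathcal E'\in X_*(G_0^{\rm ab})$ by a bounded amount. So this degree stays at bounded distance from the $\Gamma$-invariant subspace, in which the image of $\Xi$ is a lattice. Modulo $\Xi$, the bundles $\mathcal E'$ therefore form a bounded family.

Choose a faithful representation $\mathcal V$ of $\mathcal G$ such that $\operatorname{Bun}_{\mathcal G}\to\operatorname{Bun}_{\mathrm{GL}(\mathcal V)}$ is of finite type [AH, §2]. The pullback of $\mathcal V_{\mathcal E}$ to $X'$ is a bounded modification of a vector bundle associated with $\mathcal E'$. Hence the slopes of $\mathcal V_{\mathcal E}$ are bounded, and the lemma follows. ∎

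### 2.3. Strategy of the proof

**2.3.1.** Let $\mathbf H$ be a connected reductive group over $F_u$. We use two results of Fargues and Scholze.

- Every irreducible smooth $\overline{\mathbb Q}_\ell$-representation $\tau$ of $\mathbf H(F_u)$ has a semisimple parameter $\varphi_\tau$. This is compatible with class field theory for tori, twisting, central characters and normalized parabolic induction [FS, Theorem I.9.6].
- Let $W$ be a representation of ${}^L\mathbf H$ on a finite free $\mathcal O_E$-module, and let $\gamma$ lie in the Weil group. Then there is an element of the center of the category of smooth $\mathcal O_E[\mathbf H(F_u)]$-modules which acts on each $\tau$ by $\operatorname{tr}(\varphi_\tau(\gamma),W)$ [FS, Chapter IX]; see also [DHKM, §1].

For $i\in\Delta$, choose a positive multiple $\lambda_i$ of the sum of the fundamental coweights in $i$ which is a cocharacter of $G_0^{\rm der}$. The Weyl module $W_i$ of $\widehat G$ with highest weight $\lambda_i$ extends to $\widehat G\rtimes\Gamma$. We restrict it to ${}^L\mathbf J$, which is a Levi subgroup of ${}^LG_{F_u}$. Fix $\gamma$ corresponding to $t^{-1}$ under class field theory. We define $T_i$ to be the central element attached to $(W_i,\gamma)$.

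Put $\delta=\deg(u)\,[X':X_k]$ and $\omega_i=\delta\lambda_i\in\mathbb Z_{\ge0}^\Delta$.

**2.3.2.** Let $\Delta_Y$ be the set of $i\in\Delta$ such that

- $G$ has a $b\sigma_u$-stable parabolic of type $i$ over $\breve F_u$, and
- $G$ has a parabolic of type $i$ over $F_v$ for every place $v\ne u$ lying under no leg.

We prove the theorems with $\mathscr A=\mathcal O_E[T_i:i\in\Delta_Y]$.

Suppose that $b=1$ and that $G$ is quasi-split at the places under the legs. Then $i\in\Delta_Y$ means that the flag variety of type $i$ has a point over every completion of $F$. By Harder's Hasse principle for projective homogeneous spaces (see [NT] for function fields), this is equivalent to having an $F$-point. So in this case $|\Delta_Y|$ is the semisimple $F$-rank of $G$.

**2.3.3.** For $S\subset\Delta$ and $\mu\in\mathbb Z^\Delta$, put
$$H_S(\mu)=H^*\Phi\Big(\mathcal L_\mu\Big/\sum_{j\in S}\mathcal L_{\mu-\epsilon_j}\Big).$$
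This is the compactly supported cohomology of the locus where $\nu\le\mu$ and $\nu_j=\mu_j$ for all $j\in S$. It is finitely generated over $\mathcal O_E$.

For $\mu\le\mu'$, the inclusions of sheaves give maps $\iota:H_S(\mu)\to H_S(\mu')$. For $j\notin S$ there is an exact sequence
$$H_S(\mu-\epsilon_j)\xrightarrow{\iota}H_S(\mu)\xrightarrow{\rm res}H_{S\cup\{j\}}(\mu).\tag{3}$$

We call $\mu$ *deep* if all the $a_i(\mu)$ exceed a sufficiently large constant. When an integer $c$ occurs in a statement, this constant may depend on $c$.

**Lemma 2.3.4.** *For deep $\mu$ there are maps $T_i:H_S(\mu)\to H_S(\mu+\omega_i)$, and the following hold.*

*(i) These maps commute with each other, with $\iota$ and with $\rm res$. For $S=\emptyset$ they are compatible with the action of $T_i$ on $H_c^*(Y_K,\mathcal F)$.*

*(ii) If $i\in S$, then $T_i$ is bijective.*

*(iii) If $S\not\subset\Delta_Y$, then $H_S(\mu)=0$.*

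This lemma is proved in 2.6.

**2.3.5.** Let $\rho$ be a sufficiently divisible positive multiple of $\sum_i\omega_i$. For each $S$ there is a unique decomposition
$$\rho=\sum_{i\in S}m_{S,i}\,\omega_i+\rho^S,\qquad\rho^S\in\sum_{j\notin S}\mathbb Z\epsilon_j,$$
with integers $m_{S,i}$. We have $a_j(\rho^S)=a_j(\rho)>0$ for $j\notin S$. So $\rho^S$ is dominant for the Levi of type $S$, which gives $\rho^S\ge0$. It follows that $a_i(\rho^S)\le0$ for $i\in S$, and hence $m_{S,i}>0$.

The operators $\theta_S=\iota\circ\prod_{i\in S}T_i^{m_{S,i}}$ raise the index $\mu$ by $\rho$. Let $\mathscr R$ be the polynomial ring over $\mathcal O_E$ on the $\theta_S$ with $S\subset\Delta_Y$, all placed in degree one. By Lemma 2.3.4(i), for any $S$ and $\mu$ and for $n_0$ large,
$$M_S(\mu)=\bigoplus_{n\ge n_0}H_S(\mu+n\rho)$$
is a graded $\mathscr R$-module. Whether it is finitely generated does not depend on $n_0$.

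**Proposition 2.3.6.** *Every $M_S(\mu)$ is finitely generated over $\mathscr R$.*

The $Y^{\le n\rho}$ exhaust $Y_K$, so $H^*_c(Y_K,\mathcal F)=M_\emptyset(0)/(\theta_\emptyset-1)$. On this quotient $\mathscr R$ acts through $\mathscr A$. Theorems 1 and 2 therefore follow from the proposition.

**Proof of Proposition 2.3.6 admitting Lemma 2.3.4.** We use descending induction on $S$. By (iii) we may assume that $S\subset\Delta_Y$.

By (ii), the quotient $M_S(\mu)/\theta_SM_S(\mu)$ agrees in large degrees with the cokernel of $\iota:M_S(\mu-\rho^S)\to M_S(\mu)$. This $\iota$ is a composite of finitely many maps $M_S(\kappa-\epsilon_j)\to M_S(\kappa)$ with $j\notin S$. By (3), the cokernel of each of them embeds $\mathscr R$-linearly in $M_{S\cup\{j\}}(\kappa)$, which is finitely generated by induction.

Since $\mathscr R$ is noetherian, $M_S(\mu)/\theta_SM_S(\mu)$ is finitely generated. The graded Nakayama lemma concludes the proof. ∎

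### 2.4. Deep strata

**2.4.1.** Let $\mathcal P_S$ be the set of $b\sigma_u$-stable parabolics of type $S$ of $G$ over $k'((t))$. For such a $P$, the space $\mathfrak n_P$ is a sub-isocrystal, so $P$ is normalized by $\beta$.

The fixed locus of $\beta$ in the flag variety is a finite disjoint union of flag varieties of the centralizer of $\beta$. By decency, $b\sigma_u$ descends this locus to $F_u$, and $\mathcal P_S$ is its set of $F_u$-points. Thus $\mathcal P_S$ is independent of $k'$. It is compact and is a finite union of open $J$-orbits. Every open subgroup of $J$ has finitely many orbits on it, all of them open.

For $P\in\mathcal P_S$, the group $\mathbf J\cap P$ is a parabolic $F_u$-subgroup of $\mathbf J$. Choose a maximal $F_u$-torus in it, and write $Q_P=L_PU_P$ for the resulting Levi decomposition of its $F_u$-points. For $i\in S$, this torus has a unique cocharacter $\lambda_{i,P}$ which is conjugate to $\lambda_i$, central in the Levi of $P$, and nonnegative on $\mathfrak n_P$. By uniqueness it is defined over $F_u$. Put
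$$z_{i,P}=\lambda_{i,P}(t^{-1}).$$
The class of $z_{i,P}$ modulo $U_P$ does not depend on the torus.

Call a parabolic $P$ of $y$ *stable* if it is fixed by $\Gamma'$. It then descends to a $\phi$-stable parabolic over $k'(X)$, which $\psi$ carries to some $P_u\in\mathcal P_S$. Replacing $y$ by $yg$ replaces $P_u$ by $g^{-1}P_ug$. Regluing by $l\in Q_{P_u}$ transforms the lattice in $\mathfrak n_P$ by $\operatorname{Ad}(l)$, so
$$\deg_{ylg}P=\deg_{yg}P-\delta\operatorname{val}\chi_S(l)\qquad(g\in J).\tag{4}$$

**Lemma 2.4.2.** *There is a constant $c_0>0$ with the following properties.*

*(i) If $a_i(\nu(y))\ge c_0$, then $P_i(y)$ is defined and stable, and $i\in\Delta_Y$. We then put $\pi_i(y)=P_i(y)_u\in\mathcal P_i$.*

*(ii) Let $c\ge0$, and let $a_i(\mu)$ be large in terms of $c$. Suppose that $\nu(y)\le\mu$ and that $P$ has type $i$ and $\deg_yP\ge\mu_i-c$. Then $a_i(\nu(y))\ge c_0$ and $P=P_i(y)$.*

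*(iii) For $c$ and $\mu$ as in (ii), $\pi_i$ is continuous on $D=\{y\in\widetilde Y:\nu(y)\le\mu,\ \nu_i(y)\ge\mu_i-c\}$.*

**Proof.** (i) Take $c_0$ larger than all the numbers $|\langle\alpha,\tilde\nu-\nu\rangle|$ with $\alpha$ simple, so that $P_i(y)$ is defined. Let $w$ run through a finite set of generators of $\Gamma'$. By (1), the degree of $wP_i(y)$ is at bounded distance from $\nu_i(y)$. For $c_0$ large, Lemma 2.2.3(ii) forces $wP_i(y)=P_i(y)$.

At a place $v\neq u$ under no leg, Lang's theorem trivializes the local shtuka. So $P_i(y)$ gives a parabolic over $F_v$, and $i\in\Delta_Y$.

(ii) Lemma 2.2.3(i) gives $\nu_i(y)\ge\mu_i-c-c_1$. So $a_i(\nu(y))$ is large by (2), and Lemma 2.2.3(ii) applies.

(iii) Let $K'\subset K$ be open. We show that the map from $D/K'$ to the finite set of $K'$-orbits in $\mathcal P_i$ has constructible fibres and is constant along specializations.

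Fix a point of $X'$ over $\bar u$, with uniformizer $t'$. Let $\mathcal D_y\subset V_{\mathcal E'}$ be the line subbundle attached to $P_i(y)$ in the proof of Lemma 2.2.3. Through $\psi$ it gives a line in $V\otimes k'[[t']]$. For $n$ large, the reduction of this line modulo $t'^n$ determines the $K'$-orbit of $\pi_i(y)$.

Each $\tilde\nu$-stratum has a surjective cover of finite type over which the canonical reduction, and $\psi$ modulo $t'^n$, exist in families. On this cover the reduced line defines a morphism to a $k$-scheme of finite type. Constructibility follows from Chevalley's theorem.

A specialization is represented by an $R$-point of $\widetilde Y$ with generic and closed points $\eta,s\in D$, where $R$ is a valuation ring with algebraically closed fraction field. By properness of the Quot scheme, $\mathcal D_\eta$ extends to a subsheaf $\mathcal D$ with $R$-flat quotient. The saturation of its special fibre defines a parabolic of $s$ of degree at least $\nu_i(\eta)\ge\mu_i-c$. By (ii), this parabolic is $P_i(s)$.

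On the other hand, $\pi_i(\eta)$ corresponds to a line defined over $k[[t']]$. Over $\operatorname{Frac}(R)[[t']]$, the sheaf $\mathcal D$ is contained in this constant line. The same therefore holds over $R[[t']]$, and hence at $s$. So $\pi_i(s)=\pi_i(\eta)$. ∎

We enlarge $c_0$ so that, by (iii) with $c=0$, the map $\pi_i$ is continuous on every stratum with $a_i(\nu)\ge c_0$. When $a_i(\nu(y))\ge c_0$ for all $i\in S$, the parabolic $P_S(y)=\bigcap_{i\in S}P_i(y)$ is stable. We write $\pi_S(y)\in\mathcal P_S$ for its image.

**Lemma 2.4.3.** *Suppose that $a_i(\nu(y))\ge c_0$ for all $i\in S$, and put $P=\pi_S(y)$. Let $g\in U_P\prod_{i\in S}z_{i,P}^{n_i}$ with $n_i\in\mathbb Z$, and put $\nu'=\nu(y)+\sum n_i\omega_i$. If $a_i(\nu')\ge c_0$ for all $i\in S$, then $\nu(yg)=\nu'$ and $P_S(yg)=P_S(y)$.*

**Proof.** Regluing by $U_P$ does not change the Levi bundle of the parabolic $P_S(y)$. Regluing by $z_{i,P}$ twists it by a central torsor of degree $\omega_i$. So at $yg$ this Levi bundle has Harder–Narasimhan type $\tilde\nu(y)+\sum n_i\omega_i$. By the choice of $c_0$, this coweight is strictly positive on the simple roots in the orbits $i\in S$. The canonical reduction of the Levi bundle therefore satisfies the conditions that characterize the canonical parabolic of $yg$. ∎

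**2.4.4.** Suppose that $a_i(\nu)\ge c_0$. By Lemma 2.4.3, the set $\{gK:\nu(yg)=\nu\}$ is partitioned into the *$i$-classes* $gU_{\pi_i(yg)}K/K$. An element of the stalk $(\mathcal L_{=\nu})_y$ is called *$i$-cuspidal* if its coefficients sum to zero on every $i$-class.

**Lemma 2.4.5.** *The $i$-cuspidal elements are the stalks of a subsheaf $\mathcal N_i^\nu\subset\mathcal L_{=\nu}$. There is a constant $c_2\geq c_0$, independent of $\nu$, such that $\Phi$ kills every sheaf obtained by finite sums and intersections from the $\mathcal N^\nu_i$ with $a_i(\nu)\ge c_2$.*

**Proof.** Let $S=\{i:a_i(\nu)\ge c_0\}$. For $P\in\mathcal P_S$, put
$$Z(\nu,P)=\{y\in\widetilde Y:\nu(y)=\nu,\ \pi_S(y)=P\},\qquad K_P=K\cap Q_P.$$
By continuity of $\pi_S$, the stack $Y^{=\nu}$ is the disjoint union of the open and closed substacks $Z(\nu,P)/K_P$, where $P$ runs through representatives of the finitely many $K$-orbits. For $i\in S$, let $U_i\subset U_P$ be the unipotent group attached to the parabolic of type $i$ containing $P$. It is normal in $Q_P$.

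By Lemma 2.4.3, the group $K_PU_P$ acts on $Z(\nu,P)$. This group is an increasing union of compact open pro-$p$ subgroups. Hence
$$\mathsf H(\nu,P)=\varinjlim_{K'}H_c^*(Z(\nu,P)/K',\mathcal F_1),$$
where $K'$ runs through its compact open subgroups, is a smooth representation of $K_PU_P$. Its $K'$-invariants are the finite group $H_c^*(Z(\nu,P)/K',\mathcal F_1)$.

*Step 1. If $a_i(\nu)$ is large, every $K_P$-fixed vector of $\mathsf H(\nu,P)$ is fixed by $U_i$.*

Write $\nu=\nu_0+\sum_{j\in S}n_j\omega_j$, with $n_j\ge0$ and $c_0\le a_j(\nu_0)<c_0+a_j(\omega_j)$ for $j\in S$. Only finitely many $\nu_0$ occur for nonempty strata, so we may fix $\nu_0$ and $P$.

Put $z=\prod z_{j,P}^{n_j}$. By Lemma 2.4.3, $y\mapsto yz$ is an isomorphism $Z(\nu_0,P)\to Z(\nu,P)$ over $\mathcal Y$. So we must show that the $zK_Pz^{-1}$-fixed vectors of $\mathsf H(\nu_0,P)$ are fixed by $U_i$.

Conjugation by $\prod_j\lambda_{j,P}(x_j)$ extends to a continuous map $\mathcal O_u^S\times Q_P\to Q_P$. This map equals $1$ on $\mathcal O_u^S\times\{1\}$ and on $\{x_i=0\}\times U_i$. Since $\mathcal O_u^S$ is compact, we obtain two facts:

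- there is a compact open subgroup $K^\flat$ of $Q_P$ contained in all the groups $zK_Pz^{-1}$;
- any given element of $U_i$ lies in $zK_Pz^{-1}$ once $n_i$ is large, whatever the other $n_j\geq 0$ are.

The set $\mathsf H(\nu_0,P)^{K^\flat}$ is finite. For each of its vectors not fixed by $U_i$, choose an element of $U_i$ that moves it. For $n_i$ large, all the chosen elements lie in $zK_Pz^{-1}$. This proves Step 1 and defines $c_2$.

*Step 2. Conclusion.*

Write $U_P=\bigcup_mU^{(m)}$ as an increasing union of compact open subgroups normalized by $K_P$. The map
$$Z(\nu,P)/K_P\to Z(\nu,P)/K_P(U_i\cap U^{(m)})$$
is a morphism over $\mathcal Y$, and it is finite étale of $p$-power degree. Averaging along its fibres, for all the representatives $P$, defines an idempotent $e_{i,m}$ on $\mathcal L_{=\nu}$. For fixed $m$ these idempotents commute, because the groups $U_i\cap U^{(m)}$ are normal in $K_PU^{(m)}$.

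The $i$-cuspidal elements are the stalks of the increasing union $\mathcal N_i^\nu=\bigcup_m\ker e_{i,m}$. If $a_i(\nu)\ge c_2$, Step 1 shows that $e_{i,m}$ acts as the identity on $H^*\Phi_1(\mathcal L_{=\nu})$.

A sheaf as in the statement is thus an increasing union of images of idempotents, each a polynomial without constant term in these $1-e_{i,m}$. Each such image is killed by $\Phi_1$. Since $\Phi_1$ commutes with filtered colimits, the union is killed by $\Phi_1$, and hence by $\Phi$. ∎

### 2.5. Constant terms and the action of the center

**2.5.1.** Let $P$ be a stable parabolic of $y$ of type $j\in\Delta$. By (4), the function $g\mapsto\deg_{yg}P$ defines a grading of $\mathcal O_E[U_{P_u}\backslash J/K]$. For $f\in\mathcal L_y$, let $\operatorname{CT}_{P,n}(f)$ be the component of degree $n$ of the image of $f$ in this module.

For $c\ge0$ and $\mu$ deep, put
$$(\mathcal L_{\mu,c})_y=\{f\in(\mathcal L_{\mu+c})_y:\ \operatorname{CT}_{P,n}(f)=0\text{ for all }j,\text{ all stable }P\text{ of type }j,\text{ and all }n>\mu_j\}.$$
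These modules increase with $\mu$ and with $c$.

Suppose that $\nu(yg)\le\mu+c$ and $n\ge\mu_j$. By (2) and Lemma 2.4.2(ii),
$$\deg_{yg}P=n\iff \nu_j(yg)=n\ \text{ and }\ P=P_j(yg).\tag{5}$$
When this holds, $U_{P_u}gK/K$ is the $j$-class of $gK$. Therefore, for $f\in(\mathcal L_{\mu+c})_y$,
$$f\in(\mathcal L_{\mu,c})_y\iff f^\nu\text{ is }j\text{-cuspidal whenever }\nu\le\mu+c\text{ and }\nu_j>\mu_j.\tag{6}$$
In particular $(\mathcal L_{\mu,0})_y=(\mathcal L_\mu)_y$.

**Lemma 2.5.2.** *The modules $(\mathcal L_{\mu,c})_y$ are the stalks of a subsheaf $\mathcal L_{\mu,c}\subset\mathcal L$.*

**Proof.** Fix $j$, and let $D$ be the closed substack of $Y^{\le\mu+c}$ where $\nu_j>\mu_j$. We must show that a local section of $\mathcal L_{\mu+c}$ which satisfies condition (6) for this $j$ at one point satisfies it near that point.

Locally, such a section is a combination of two kinds of terms, built from local sections $s,s'$ of $Y^{\le\mu+c}\to\mathcal Y$:

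- terms $[s]$, where $s$ is outside $D$ at the given point;
- terms $[s]-[s']$, where $s$ and $s'$ are in $D$ and in the same $j$-class at the given point.

The first property persists nearby, since $D$ is closed.

For the second kind, write locally $s'=s_1g$, where $s_1$ lifts $s$ to the level $K'=K\cap gKg^{-1}$. At a point where $s$ is in $D$, the two sections are in the same $j$-class exactly when $g\in U_{\pi_j(s_1)}K$. This condition depends only on the $K'$-orbit of $\pi_j(s_1)$, which is locally constant on $s^{-1}(D)$ by Lemma 2.4.2(iii). The same holds with $s$ and $s'$ exchanged. So at each nearby point, either both sections are outside $D$, or they are in the same $j$-class. ∎

**Lemma 2.5.3.** *Let $\mathcal M$ be given by an expression in finite sums and intersections of sheaves $\mathcal L_{\mu,c}$, with all $\mu$ deep. Let $\mathcal M^0\subset\mathcal M$ be given by the same expression with every $c$ replaced by $0$. Then $\Phi(\mathcal M^0)\to\Phi(\mathcal M)$ is an isomorphism.*

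**Proof.** Choose $\kappa$ with $\mathcal M\subset\mathcal L_\kappa$. A total order refining $\le$ gives a finite filtration of $\mathcal L_\kappa$ with graded pieces $\mathcal L_{=\nu}$. By (6), the stalks of all the subsheaves considered are direct sums of their $\nu$-components. Passing to graded pieces therefore commutes with sums and intersections.

Again by (6), the $\nu$-th graded piece of $\mathcal L_{\mu,c}$ is:

- $\mathcal L_{=\nu}$, if $\nu\le\mu$;
- zero, if $\nu\not\le\mu+c$;
- the intersection of the $\mathcal N_j^\nu$ over the $j$ with $\nu_j>\mu_j$, in the remaining case.

In the last case, (2) gives $a_j(\nu)\ge c_2$ for all these $j$.

So for each $\nu$ there are two possibilities. Either the graded pieces of $\mathcal M^0$ and $\mathcal M$ both equal $\mathcal L_{=\nu}$. Or the first is zero, and the second is killed by $\Phi$ by Lemma 2.4.5. ∎

**Lemma 2.5.4.** *Let $P$ be a stable parabolic of $y$ of type $j$. Let $f\in\mathcal L_y$ satisfy $\operatorname{CT}_{P,n}(f)=0$ for all $n>n_1$. Then $\operatorname{CT}_{P,n}(T_if)=0$ for all $n>n_1+(\omega_i)_j$. If $j=i$, there is moreover a unit $\zeta_P\in\mathcal O_E^\times$, independent of $f$, such that*
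$$\operatorname{CT}_{P,\,n_1+(\omega_i)_i}(T_if)=\zeta_P\,z_{i,P_u}\cdot\operatorname{CT}_{P,n_1}(f).$$

**Proof.** Write $L=L_{P_u}$ and $U=U_{P_u}$. The module $\mathcal O_E[U\backslash J/K]$ is free, so we may extend scalars to $\overline{\mathbb Q}_\ell$. It is the Jacquet module of $\mathcal O_E[J/K]$, with $L$ acting by left translation.

By [BD, 2.13–2.16] and Frobenius reciprocity, the center of $J$ acts on normalized Jacquet modules through the center of $L$. By compatibility with parabolic induction, $T_i$ acts through the element $\tau\mapsto\operatorname{tr}(\varphi_\tau(\gamma),W_i)$ of the center of $L$. We regard this element as a distribution on $L$. Normalization only multiplies it by a character with values in $q^{\mathbb Z/2}$, which does not affect the statement.

The character $\chi_j$ of $L$ is a Galois-invariant central cocharacter of $\widehat L$. It splits $W_i$ into ${}^LL$-modules $W^{(m)}$, where $W^{(m)}$ has the weights $\lambda$ with $\langle\chi_j,\lambda\rangle=m$. Only values $m\le\langle\chi_j,\lambda_i\rangle$ occur.

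Let $T^{(m)}$ be the central distribution attached to $(W^{(m)},\gamma)$. Compatibility with twisting gives
$$T^{(m)}(\tau\otimes x^{-\operatorname{val}\chi_j})=x^m\,T^{(m)}(\tau)\qquad(x\in\overline{\mathbb Q}_\ell^\times).$$
An element of the Bernstein center is determined by its values on irreducible representations. So $T^{(m)}$ is supported on $\{l:-\operatorname{val}\chi_j(l)=m\}$. By (4), it raises degrees by exactly $\delta m\le(\omega_i)_j$. This proves the first assertion.

Now let $j=i$. Every weight of $W_i$ other than $\lambda_i$ is $\le\lambda_i-\check\alpha$ for some $\alpha\in i$, and $\langle\chi_i,\check\alpha\rangle>0$. So the top piece $W^{(m)}$ is the line of weight $\lambda_{i,P_u}$. By compatibility with central characters, the corresponding $T^{(m)}$ is a root of unity times the Dirac mass at $\lambda_{i,P_u}(t^{-1})=z_{i,P_u}$. The resulting constant $\zeta_P$ is an $\ell$-adic unit, and it lies in $\mathcal O_E$ because $T_i$ is integral. ∎

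### 2.6. Proof of Lemma 2.3.4

Assertion (iii) follows from (2) and Lemma 2.4.2(i), since the locus in question is empty.

*Step 1. Construction of the maps, and proof of (i).*

Each $T_i$ sends $[gK]$ to a combination of classes $[ghK]$, with $h$ in a fixed compact set. By (1) and Lemma 2.2.3(i), there is therefore an integer $d\ge1$ such that $T_i\mathcal L_\kappa\subset\mathcal L_{\kappa+d}$ for all $i$ and $\kappa$. We only use values $c\le2d$, which fixes the meaning of "deep".

Lemma 2.5.4 now gives
$$T_i\,\mathcal L_{\mu,c}\subset\mathcal L_{\mu+\omega_i,\,c+d}\qquad(c\le d).\tag{7}$$
By Lemma 2.5.3, for every $c\le 2d$ the inclusions of sheaves induce an isomorphism
$$H_S(\mu)\xrightarrow{\sim}H^*\Phi\Big(\mathcal L_{\mu,c}\Big/\sum_{j\in S}\mathcal L_{\mu-\epsilon_j,c}\Big).$$
Thus (7) defines $T_i:H_S(\mu)\to H_S(\mu+\omega_i)$, and the map does not depend on $c$.

All the maps in (i) are induced on subquotients of $\mathcal L$ either by the identity or by the commuting endomorphisms $T_i$. This proves (i).

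*Step 2. Proof of (ii).*

Let $i\in S$ and $\mu'=\mu+\omega_i$. Put
$$\mathcal K=\mathcal L_\mu\cap\mathcal L_{\mu-\epsilon_i,1},\qquad\mathcal K'=\mathcal L_{\mu'-\epsilon_i,\,d+1}.$$
On a stalk at $y$, let $C=(\operatorname{CT}_{P,\mu_i})_P$ and $C'=(\operatorname{CT}_{P,\mu'_i})_P$, where $P$ runs through the stable parabolics of type $i$. By definition, $\mathcal K$ is the kernel of $C$ on $\mathcal L_\mu$, and $\mathcal K'\cap\mathcal L_{\mu',d}$ is the kernel of $C'$ on $\mathcal L_{\mu',d}$.

Let $\kappa$ be $\mu$, or $\mu-\epsilon_j$ with $j\ne i$. By (5), the image $C((\mathcal L_\kappa)_y)$ is free on the set of pairs $(P,U_{P_u}gK)$ such that
$$\nu(yg)\le\kappa,\qquad\nu_i(yg)=\kappa_i,\qquad P=P_i(yg).$$
The image $C'((\mathcal L_{\kappa+\omega_i})_y)$ has the same description, with $\kappa+\omega_i$ in place of $\kappa$. By Lemma 2.4.3, left translation by $z_{i,P_u}$ is a bijection between these two sets of pairs.

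By Lemma 2.5.4, on $\mathcal L_\mu$ the map $C'\circ T_i$ equals $C$ followed by this translation, up to a unit on each $P$-component. Hence
$$\mathcal L_\mu\cap T_i^{-1}\mathcal K'=\mathcal K,\qquad T_i\mathcal L_\kappa+\mathcal K'=\mathcal L_{\kappa+\omega_i}+\mathcal K'.$$
So $T_i$ induces an isomorphism of sheaves
$$\frac{\mathcal L_\mu}{\mathcal K+\sum_{j\in S\smallsetminus\{i\}}\mathcal L_{\mu-\epsilon_j}}\ \xrightarrow{\ \sim\ }\ \frac{\mathcal L_{\mu'}+\mathcal K'}{\mathcal K'+\sum_{j\in S\smallsetminus\{i\}}\mathcal L_{\mu'-\epsilon_j}}.$$

Replacing every $c$ by $0$ turns $\mathcal K$ into $\mathcal L_{\mu-\epsilon_i}$ and $\mathcal K'$ into $\mathcal L_{\mu'-\epsilon_i}$. By Lemma 2.5.3, applying $H^*\Phi$ therefore gives an isomorphism $H_S(\mu)\to H_S(\mu')$. It is the map of Step 1, as one sees by mapping the right-hand side to $\mathcal L_{\mu',2d}/\sum_{j\in S}\mathcal L_{\mu'-\epsilon_j,2d}$. ∎

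## 3. Applications

### 3.1. Hecke-finite classes

Take $b=1$, generic legs and a Satake sheaf $\mathcal F$. Then the global Hecke algebra acts on $H=H^j_c(Y_K,\mathcal F)$, and $u$ may be any place.

**Corollary 3.1.1.** *(i) The torsion of $H$ has bounded exponent. The image of the global Hecke algebra in $\operatorname{End}(H)$ is a finitely generated $\mathscr A$-module.*

*(ii) A class in $H\otimes E$ generates a finite dimensional space under the global Hecke algebra if and only if it does so under $\mathscr A$. These classes form a finite dimensional space.*

In particular, the Hecke-finite part defined in [La] is finite dimensional for every connected reductive $G$. For split $G$, this finite dimensionality and the bound on torsion are due to Xue [X1], [X3].

**Proof.** The $\mathscr A$-module $H$ is noetherian, so its torsion submodule and $\operatorname{End}_{\mathscr A}(H)$ are finitely generated. The global Hecke algebra commutes with $\mathscr A$, because the $T_i$ are central. This gives (i).

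The $\mathscr A$-finite classes of $H\otimes E$ form a finitely generated $\mathscr A\otimes E$-module, which is therefore finite dimensional. This space is stable under every operator commuting with $\mathscr A$. This gives (ii). ∎

### 3.2. The number of operators

**Proposition 3.2.1.** *Let $I=\emptyset$, $b=1$ and $\mathcal F=\mathcal O_E$, and let $K$ be as in 2.1.3. Let $r$ be the semisimple $F$-rank of $G$. Then the $r$ operators $T_i$ are algebraically independent on $H=H_c^0(Y_K,\mathcal F)\otimes E$. Moreover, $H$ is not finitely generated over any commutative algebra generated by fewer than $r$ Hecke operators.*

**Proof.** Here $H$ is the space of finitely supported functions on the points of $Y_K$. Let $y$ be the trivial shtuka, and let $P$ be a minimal $F$-parabolic of $G$. It has type $\Delta_Y$. The proof of Lemma 2.4.3 shows that, when all the $n_i$ are large,
$$\nu\Big(y\prod_{i\in\Delta_Y} z_{i,P_u}^{n_i}\Big)=\nu_0+\sum n_i\omega_i$$
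for a fixed $\nu_0$. So for large $n$, the number of points of $Y^{\le n\rho}$ is at least a positive constant times $n^r$.

By Proposition 2.3.6, the functions supported on $Y^{\le n\rho}$ are obtained from finitely many fixed functions by applying polynomials of degree $O(n)$ in the $T_i$. If a nonzero polynomial in the $T_i$ killed $H$, these functions would span a space of dimension $O(n^{r-1})$. This is a contradiction.

Finally, suppose that $H$ is finitely generated over a commutative algebra $\mathscr B$ generated by $s$ Hecke operators. Then $\mathscr B[(T_i)]\subset\operatorname{End}_{\mathscr B}(H)$ is commutative and finite over $\mathscr B$, so it has dimension at most $s$. It contains a polynomial ring in $r$ variables, so $s\ge r$. ∎
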